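\documentclass[11pt,letterpaper,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,mathrsfs,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\mbf}[1]{\mathbf{#1}}
\newcommand{\set}[1]{\mathscr{#1}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\imb}{imb}
\DeclareMathOperator{\rt}{rt}

\title{Lossy Broadcasting in Two-Way Relay Networks without Common Reconstructions is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Timo, Grant and Kramer gave a single-letter formula for the rate-distortion function of the two-way relay downlink under a common-reconstruction constraint. We show that without this constraint no algorithm approximates the rate-distortion function to within any fixed number of bits, even for difference distortion measures. Hence the function has no computable single-letter characterisation. The same holds for the Heegard-Berger problem with two receivers. We also prove the conjecture of Timo, Grant and Kramer that the cut-set bound can be loose. It is loose for some binary sources with Hamming distortions, and its worst-case loss over all sources is exactly a factor of two.
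\end{abstract}

\section{Introduction}\label{Sec:1}

\IEEEPARstart{T}{wo} users exchange data through a relay. After the uplink, the relay holds both of their strings, $\mbf X$ and $\mbf Y$, and it broadcasts one message. Receiver $1$ knows $\mbf Y$ and wants $\mbf X$ to within distortion $d_1$. Receiver $2$ knows $\mbf X$ and wants $\mbf Y$ to within distortion $d_2$. The problem is to find the least rate $R(d_1,d_2)$ of the message.

The lossless case is classical~\cite{Sgarro,WWW}. Timo, Grant and Kramer~\cite[Thm.~1]{TGK} solved the lossy case when each receiver must also be able to reproduce the other's reconstruction. They deduced that $R(d_1,d_2)$ meets the cut-set lower bound for sources of full support and small Hamming distortions~\cite[Thm.~2]{TGK}. They left the general problem open, compared the upper bounds of~\cite{KU,SuElGamal,HB}, and conjectured that the cut-set bound is not always tight.

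The problem is a special case of that of Heegard and Berger~\cite{HB} with two receivers. The latter has been solved under various assumptions on the side information~\cite{HB,Watanabe,TOW}, and general bounds are given in~\cite{UW}. For its lossless version, Sun and Jafar~\cite{SJ} showed that the natural entropic converse can be loose. Two kinds of negative results are known for other networks. Particular single-letter bounds have been shown to be suboptimal, a recent example being Marton's bound~\cite{HLL}. Also, Li~\cite{Li} proved that exact solvability in network coding is undecidable when the network is part of the input.

We prove that even approximating $R(d_1,d_2)$ is impossible, although the network is fixed and the source is finite and memoryless. This rules out all computable formulas at once. The proof is a reduction from the theorem of Bowen, Chapman, Lubotzky and Vidick on subgroup tests~\cite{BCLV,BCV}, which is the only deep result we use without proof. Our construction uses an idea of Feige and Verbitsky from parallel repetition~\cite{FV}: players can gain by answering one repetition of a game with their questions from another.

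\textit{Notation:} We write $[n]=\{1,\ldots,n\}$ and use boldface for strings of $n$ source symbols. Logarithms are binary, $h$ is the binary entropy function, and $a\star b=a(1-b)+(1-a)b$. Linear forms on $\FF_2^D$ are identified with vectors through the standard inner product.

\textit{Paper Outline:} Section~\ref{Sec:2} contains definitions and Section~\ref{Sec:3} states the results. Section~\ref{Sec:4} treats a lossless problem with general side information. Section~\ref{Sec:5} transfers the outcome to the relay downlink and studies the cut-set bound. Section~\ref{Sec:6} lists what remains open.

\section{Formal Problem Statement \& Definitions}\label{Sec:2}

\subsection{Source Coding}

An \emph{instance} consists of a pmf $q_{XY}$ on $\set X\times\set Y$ and non-negative distortion measures $\delta_1$ on $\set X\times\hat{\set X}$ and $\delta_2$ on $\set Y\times\hat{\set Y}$. All alphabets are finite, and every source letter has a reconstruction of distortion zero. The instance is \emph{rational} if all its entries are. A \emph{difference} distortion measure is a function of $x-\hat x$, where $\set X=\hat{\set X}$ is a cyclic group.

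Let $(\mbf X,\mbf Y)$ be iid with law $q_{XY}$. A code forms a message $M=f(\mbf X,\mbf Y)\in\set M$ and reconstructions $\hat{\mbf X}=g_1(M,\mbf Y)$ and $\hat{\mbf Y}=g_2(M,\mbf X)$. Its rate is $\frac1n\log|\set M|$. Its distortions are $\frac1n\sum_i\EE\delta_1(X_i,\hat X_i)$ and $\frac1n\sum_i\EE\delta_2(Y_i,\hat Y_i)$.

\begin{definition}
The rate-distortion (RD) function $R(d_1,d_2)$ is the least $r$ such that, for every $\epsilon>0$, some code has rate at most $r+\epsilon$ and distortions at most $d_1+\epsilon$ and $d_2+\epsilon$.
\end{definition}

Let $R_{X|Y}(d_1)$ be the minimum of $I(X;\hat X|Y)$ subject to $\EE\delta_1(X,\hat X)\le d_1$, and define $R_{Y|X}(d_2)$ likewise. The cut-set lower bound and the one-description upper bound are~\cite{TGK,KU}
\begin{align*}
R_L(d_1,d_2)&=\max\{R_{X|Y}(d_1),R_{Y|X}(d_2)\},\\
R_U^*(d_1,d_2)&=\min\max\{I(X;C|Y),I(Y;C|X)\}.
\end{align*}
The minimum is over all $C$ with at most $|\set X||\set Y|+2$ values for which some functions of $(C,Y)$ and $(C,X)$ meet the two distortion constraints. Sending two conditional RD codewords shows that $R\le 2R_L$.

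\subsection{Lossless Computation and Guessing}

A \emph{computation problem}~\cite{SJ} is a pmf of finite random variables $(A,B,T_1,T_2)$. The transmitter sees iid copies of all four and broadcasts one message. Receiver $1$ has $\mbf A$ and wants $\mbf T_1$, and receiver $2$ has $\mbf B$ and wants $\mbf T_2$. Let $R_{CB}$ be the least rate at which both average symbol error probabilities can be made to vanish. This is the Heegard-Berger RD function, at zero distortion, of a source whose side information is a function of the source letter.

Let $\set T$ be the alphabet of $T=(T_1,T_2)$. We also consider guessing with no message:
\[
\omega_n=\max_{g_1,g_2}\Pr[g_1(\mbf A)=\mbf T_1,\ g_2(\mbf B)=\mbf T_2],\qquad E=-\lim_{n\to\infty}\tfrac1n\log\omega_n .
\]
Since $\omega_{n+n'}\ge\omega_n\omega_{n'}$, the limit exists, $\omega_n\le2^{-nE}$ for all $n$, and $0\le E\le\log|\set T|$.

\begin{lemma}\label{Lem:Guess}
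$R_{CB}\ge E$.
\end{lemma}

\begin{IEEEproof}
Take a long code with rate at most $R_{CB}+\epsilon$ and symbol error probabilities at most $\epsilon<1/8$. With probability at least $1/2$, at most $4\epsilon n$ positions contain an error. In that event, append these positions and their true values of $T$ to the message. Each possible extended message defines a pair of guessing functions, so
\[
\tfrac12\le 2^{n(R_{CB}+\epsilon+h(4\epsilon)+4\epsilon\log|\set T|)}\,\omega_n .
\]
Let $n\to\infty$ and then $\epsilon\to0$.
\end{IEEEproof}

\subsection{Subgroup Tests}

A \emph{test} consists of a finite set $\set S$ of letters, a finite set $\set K$ of words in the free group on $\set S$, and a family $\set D$ of subsets of $\set K$. An \emph{action} on $[n]$ assigns a permutation $\pi_s$ to each letter, and hence a permutation $\pi_w$ to each word, with $\pi_{sw}=\pi_s\pi_w$. A point $v$ is \emph{accepted} if $\{w\in\set K:\pi_wv=v\}\in\set D$, and \emph{rejected} otherwise.

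\begin{lemma}[Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV,BCV}]\label{Lem:BCLV}
There is an algorithm that maps a Turing machine to a test and a rational $\lambda\in(0,1]$ with the following properties.
\begin{enumerate}
\item[(i)] If the machine halts, then some action has all its points accepted.
\item[(ii)] Otherwise, for every $n$, every action on $[n]$ has at least $\lambda n$ rejected points.
\end{enumerate}
\end{lemma}

This is the reduction of the halting problem to the sofic value in~\cite[Sec.~7]{BCLV}, which combines the second main theorem of~\cite{BCLV} with~\cite[Thm.~1.1]{BCV}. A test there is a distribution on finitely many pairs $(\set K,\set D)$. We have taken the conjunction of the pairs of positive probability, which preserves (i) and (ii).

We may assume that no word contains an inverse. Indeed, replace $s^{-1}$ by a new letter $\bar s$, and require in addition that $s\bar s$ fix $v$. If the new test rejects $\theta n$ points, then $\pi_{\bar s}$ and $\pi_s^{-1}$ differ at no more than $\theta n$ points. The old test then rejects at most $(1+\sum_{w\in\set K}|w|)\theta n$ points, so only $\lambda$ changes, by a computable factor. By adding words that the test ignores, we may also assume that $\set K$ contains the empty word $e$ and every letter, that $\set S\neq\emptyset$, and that $sw\in\set K$ implies $w\in\set K$.

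\section{Main Results}\label{Sec:3}

\subsection{Main Results on Computability}

\begin{theorem}\label{Thm:Main}
Let $\Phi$ be any algorithm that maps each rational instance to a rational number. Then
\[
\sup\,|\Phi-R(0,0)|=\infty,
\]
even when the supremum is restricted to instances with $\{0,1\}$-valued difference distortion measures.
\end{theorem}

Consider a single-letter expression whose auxiliary alphabets have computably bounded sizes. It optimises a continuous combination of entropies over a compact set given by finitely many polynomial constraints. It can therefore be evaluated to any accuracy, and we obtain the following.

\begin{corollary}
No such expression equals $R(d_1,d_2)$ for all instances. Each of the bounds $R_L$, $R_L^*$, $R_U$, $R_U^*$ and $R_U^{**}$ in~\cite{TGK} differs from $R$ by an unbounded amount. So does the $j$-letter extension of $R_U^*$, even if $j$ is any computable function of the instance.
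\end{corollary}

Thus the common-reconstruction constraint in~\cite[Thm.~1]{TGK} cannot be removed, whichever computable formula replaces the one given there.

\begin{remark}
Over a noiseless binary broadcast channel, the infimal bandwidth expansion that achieves $(d_1,d_2)$ is $R(d_1,d_2)$. Hence Theorem~\ref{Thm:Main} also applies to the joint source-channel problem of~\cite{TGK}.
\end{remark}

The proof passes through the lossless problem, and so it also covers the Heegard-Berger problem.

\begin{theorem}\label{Thm:CB}
No algorithm approximates $R_{CB}$ with bounded additive error on all rational computation problems. The same is true of $E$.
\end{theorem}

\subsection{Main Results on the Cut-Set Bound}

Each of the next two results proves the conjecture of~\cite[Sec.~IV-A]{TGK}, and neither uses Lemma~\ref{Lem:BCLV}. The first shows that the constant in $R\le2R_L$ is optimal.

\begin{theorem}\label{Thm:Two}
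For every $\eta>0$ there is an instance with difference distortion measures for which $R_L(0,0)\le1$ and $R(0,0)\ge2-\eta$.
\end{theorem}

The second shows that the small-distortion hypothesis in~\cite[Thm.~2]{TGK} is needed even for the equality $R=R_L$.

\begin{theorem}\label{Thm:Binary}
Let $X$ and $Y$ be binary, with Hamming distortion measures. Suppose that $0<d_1\le\min_{x,y}q_{X|Y}(x|y)$, $0<d_2\le\min_{x,y}q_{Y|X}(y|x)$, and
\[
d_1\ne d_2,\qquad H(X|Y)-h(d_1)=H(Y|X)-h(d_2),\qquad \Pr[X\ne Y]<d_1\star d_2 .
\]
Then $R(d_1,d_2)>R_L(d_1,d_2)$.
\end{theorem}

For an example, start from the doubly symmetric binary source with cross-over probability $\rho\in(0,1/2)$, and choose $d_1<\rho$ with $d_1\star d_1>\rho$. Perturb $q_{XY}$ slightly so that $H(X)\ne H(Y)$, and solve the displayed equation for $d_2$. The cut-set bound is tight for the unperturbed source~\cite[Example~1]{TGK}, so it fails arbitrarily close to a source for which it is tight.

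\section{Lossless Computation: Auxiliary Results \& Proofs}\label{Sec:4}

This section proves the following statement.

\begin{proposition}\label{Prop:Gap}
Given a Turing machine and a positive integer $C$, one can compute a rational $r$ and a finite list of rational computation problems with the following properties. If the machine halts, then some problem on the list has $R_{CB}\le r$. Otherwise every problem on the list has $E\ge r+C$.
\end{proposition}

Each source symbol will have a number of positive and negative \emph{ports}. A code can save rate by pairing ports of opposite signs at different times, and an accepted action gives a pairing that saves two bits per symbol. For the converse, we expand the probability of a correct guess in a Fourier series. We show that only terms involving nearly equal numbers of positive and negative ports matter, and that a large family of such terms must come from a nearly accepted action.

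\subsection{From a Test to Weighted Linear Forms}

Fix the test and the gap $\lambda$ given by Lemma~\ref{Lem:BCLV}. Put $\set K^*=\set K\setminus\{e\}$, $k=|\set K^*|$ and $D=2k+2$. Write the coordinates of $c\in\FF_2^D$ as $c(j,w)$, with $j\in\{1,2\}$ and $w\in\set K$.

A \emph{label} is a map $\sigma:\set K\to[2k+1]$ such that $\{w:\sigma(w)=\sigma(e)\}\in\set D$. Let $\Sigma$ be the set of labels, and let
\[
\Gamma_\sigma=\{c\in\FF_2^D: c(1,w)=c(1,e)\text{ whenever }\sigma(w)=\sigma(e)\}.
\]

Number the triples $(j,w,\gamma)\in\{1,2\}\times\set K^*\times[2k+1]$ from $0$ to $k'-1$. Give triple number $i$ the size $\mu(j,w,\gamma)=(k+1)^{k'}+(k+1)^i$. This standard subset-sum encoding has the following property.
\begin{itemize}
\item[(S)] A multiset of triples with the same total size as a set of $k$ distinct triples is equal to that set.
\end{itemize}
Indeed, the total is less than $(k+1)^{k'+1}$, so the multiset has at most $k$ elements. Its multiplicities are then digits of the total in base $k+1$.

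Let $b_w$, $w\in\set K^*$, be distinct powers of two with sum $b$, and fix an integer $Q>4bD^4/\lambda$. To each label $\sigma$ we attach the following \emph{items}, where $j\in\{1,2\}$ and $w=sw'\in\set K^*$ has first letter $s$.
\[
\begin{array}{lll}
\text{item}&\text{linear form}&\text{weight}\\ \hline
\text{root }j& c(j,e)&-Q\sum_{\tilde w\in\set K^*}\mu(j,\tilde w,\sigma(e))\\
\text{slot }(j,w)& c(j,w)&+Q\,\mu(j,w,\sigma(w))\\
\text{negative check }w& c(1,w')+c(2,e)&-b_w\\
\text{positive check }w& c(1,w)+c(2,s)&+b_w
\end{array}
\]
There are at most $2D$ items. An item of weight $\pm a$ is given $a$ \emph{ports} of the same sign, each carrying the item's form. Add ports carrying the zero form until every label has exactly $P$ positive and $P$ negative ports, for some integer $P$. Let $\xi_{\sigma,p}$ be the form on port $p$ of label $\sigma$.

Given labels $\sigma_1,\ldots,\sigma_n$ and $c=(c_1,\ldots,c_n)\in(\FF_2^D)^n$, let $I_+(c)$ and $I_-(c)$ be the sets of positive and negative ports $(v,p)$ with $\langle\xi_{\sigma_v,p},c_v\rangle=1$. The \emph{imbalance} of $c$ is
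\[
\imb(c)=|I_+(c)|-|I_-(c)| .
\]
It equals the total weight of the items whose forms take the value $1$ at $c$.

\begin{lemma}\label{Lem:Complete}
Suppose an action on $[n]$ has all its points accepted. Then there are labels $\sigma_1,\ldots,\sigma_n$, a subspace $\set C\subseteq\prod_v\Gamma_{\sigma_v}$ of dimension $2n$, and a perfect matching of the positive ports with the negative ports, such that the forms on matched ports agree on $\set C$.
\end{lemma}

\begin{IEEEproof}
Join $u$ to $\pi_wu$ whenever $w\in\set K^*$ and $\pi_wu\ne u$. This graph has degree at most $2k$, so it has a proper colouring $\gamma:[n]\to[2k+1]$. Put $\sigma_v(w)=\gamma(\pi_w^{-1}v)$. Then $\sigma_v(w)=\sigma_v(e)$ exactly when $\pi_wv=v$, so $\sigma_v$ is a label. Let $\set C$ consist of the vectors
\[
c_v(j,w)=t_j(\pi_w^{-1}v),\qquad t_1,t_2\in\FF_2^n .
\]
It has dimension $2n$ and lies in $\prod_v\Gamma_{\sigma_v}$.

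On $\set C$, root $j$ at $u$ has the same form as slot $(j,w)$ at $\pi_wu$ for every $w\in\set K^*$, and these $k+1$ weights sum to zero. The negative check $w=sw'$ at $v$ and the positive check $w$ at $\pi_sv$ have equal forms and opposite weights. Match ports within these groups. Equally many zero ports of each sign remain, and we match them arbitrarily.
\end{IEEEproof}

\subsection{Rigidity of Balanced Families}

The next lemma is a robust converse to Lemma~\ref{Lem:Complete}.

\begin{lemma}\label{Lem:Rigid}
One can compute a rational $\epsilon\in(0,1/2)$ such that the following holds for all $n$ and all labels $\sigma_1,\ldots,\sigma_n$. Suppose that $\set F\subseteq\prod_v\Gamma_{\sigma_v}$ has $|\set F|\ge2^{(2-\epsilon)n}$, and that $|\imb(c)|\le\epsilon n$ whenever $c$ is a sum of at most four members of $\set F$. Then some action on $[n]$ has fewer than $\lambda n$ rejected points.
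\end{lemma}

\begin{IEEEproof}
Put
\[
\epsilon_1=(D+1)\epsilon+h(\epsilon),\quad \epsilon_2=\epsilon+4(P+1)\sqrt{\epsilon_1},\quad \epsilon_3=\epsilon+4PD\epsilon_2,\quad \theta=18\epsilon_3+2b/Q .
\]
By the choice of $Q$, we can take $\epsilon$ so small that $D^4\theta<\lambda$.

\emph{Step 1: the roots nearly determine a member of $\set F$.}
Let $\|c\|$ be the number of positions $v$ with $c_v\ne0$. Let $\rt(c)\in\FF_2^{2n}$ list the coordinates $c_v(j,e)$, and let $|\rt(c)|$ be its Hamming weight. A position where $c_v\ne0$ but both roots vanish contributes at least $Q-b\ge1$ to the imbalance. Every position contributes at least $-P$. Hence
\begin{equation}\label{Eqn:Root}
\|c\|\le\imb(c)+(P+1)|\rt(c)| .
\end{equation}
In particular, two members of $\set F$ with the same roots differ in at most $\epsilon n$ positions. It follows that $|\rt(\set F)|\ge2^{(2-\epsilon_1)n}$.

For $t\in\FF_2^{2n}$, choose $\Psi(t)\in\set F$ whose roots are closest to $t$. Let $a$ be the mean of this distance for uniform $t$. The bounded differences inequality~\cite{McDiarmid} gives $2^{-\epsilon_1n}\le\Pr[t\in\rt(\set F)]\le\exp(-a^2/n)$. Thus $a\le\sqrt{\epsilon_1}\,n$.

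\emph{Step 2: linearisation.}
Let $t^1,t^2,t^3$ be independent and uniform, and let $t^4$ be their sum. By~\eqref{Eqn:Root},
\[
\EE\,\|\Psi(t^1)+\Psi(t^2)+\Psi(t^3)+\Psi(t^4)\|\le\epsilon_2n .
\]
We use the affine form of the Blum-Luby-Rubinfeld test~\cite{BLR,BCHKS}. If $\psi$ is a Boolean function and $\hat\psi$ denotes the Fourier transform of $(-1)^\psi$, then
\[
\Pr\Big[\sum_{i=1}^4\psi(t^i)\ne0\Big]=\tfrac12\Big(1-\sum_y\hat\psi(y)^4\Big)\ge\tfrac12\Big(1-\max_y|\hat\psi(y)|\Big).
\]
The right side is the distance from $\psi$ to the nearest affine function. Replace each slot coordinate of $\Psi$ by its nearest affine function, and replace the roots by $t$. This gives an affine map $\Psi'$ with $\EE\|\Psi(t)+\Psi'(t)\|\le D\epsilon_2n$.

Let $L$ be the linear part of $\Psi'$, so that $\rt(L(z))=z$. For \emph{every} $z$, averaging over $t$ gives a $t$ with $\|L(z)+\Psi(t)+\Psi(t+z)\|\le2D\epsilon_2n$. Changing one position changes the imbalance by at most $2P$, so
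\begin{equation}\label{Eqn:Lin}
|\imb(L(z))|\le\epsilon_3n\qquad\text{for all }z .
\end{equation}
Also, for each $z$, at most $\epsilon_3n$ positions have $L(z)_v\notin\Gamma_{\sigma_v}$. Call $v$ \emph{valid} if $L(z)_v\in\Gamma_{\sigma_v}$ for all $z$. An invalid position fails for at least half of all $z$, so at most $2\epsilon_3n$ positions are invalid.

\emph{Step 3: exact cancellation in a quotient.}
Let $\set V$ be the space of linear forms in $z$. Composing with $L$ turns each item at each position into an element of $\set V$. Root $j$ at $u$ becomes the coordinate $z_j(u)$. For $\set G\subseteq\set V$, let $\mathrm{wt}(\set G)$ be the total weight of the items in $\set G$. If $\set H$ is a subspace, then averaging~\eqref{Eqn:Lin} over the annihilator of $\set H$ gives
\[
|\mathrm{wt}(\set V\setminus\set H)|\le2\epsilon_3n .
\]
Choose $\set H$ to minimise $\mathrm{wt}(\set V\setminus\set H)+\frac12\dim\set H$. Comparison with $\{0\}$ gives $\dim\set H\le8\epsilon_3n$.

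Call the cosets of $\set H$ other than $\set H$ itself \emph{classes}. The union of $\set H$ and a class is a subspace of one more dimension. By minimality each class has weight at most $1/2$, and hence at most $0$. These integer weights sum to at least $-2\epsilon_3n$. Therefore all but at most $2\epsilon_3n$ classes have weight exactly zero.

\emph{Step 4: permutations.}
The $2n$ roots form a basis of $\set V$. Select $2n-\dim\set H$ of them that form a basis modulo $\set H$. Call a root \emph{regular} if it is selected, and its class has weight zero, contains no other root, and contains checks of total absolute weight less than $Q$. All the checks together have absolute weight $2bn$. So the number of irregular roots is at most
\[
2\dim\set H+2\epsilon_3n+2bn/Q\le\theta n .
\]
Let $\set U$ be the set of positions whose two roots are regular. Then $|\set U|\ge(1-\theta)n$.

Let $u\in\set U$. Root and slot weights are multiples of $Q$, so in the class of $z_j(u)$ the slots cancel the root exactly. By (S), this class contains exactly one slot $(j,w)$ for each $w\in\set K^*$. Its position $v=\phi_{j,w}(u)$ satisfies $\sigma_v(w)=\sigma_u(e)$. Different $u$ give different classes, so $\phi_{j,w}$ is injective on $\set U$. Extend it to a permutation of $[n]$, and let $\phi_{j,e}$ be the identity.

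Call $v$ \emph{clean} if $\phi_{j,w}^{-1}(v)\in\set U$ for all $j$ and all $w\in\set K$. At most $D\theta n$ positions are not clean. At a clean position,
\begin{equation}\label{Eqn:Clean}
L(z)_v(j,w)\equiv z_j\big(\phi_{j,w}^{-1}(v)\big)\pmod{\set H},\qquad \sigma_v(w)=\sigma_{\phi_{j,w}^{-1}(v)}(e).
\end{equation}

\emph{Step 5: the permutations compose correctly.}
Fix $w=sw'\in\set K^*$. Let $v$ be clean and put $u=\phi_{1,w'}^{-1}(v)$. The negative check $w$ at $v$ lies in the class of $z_1(u)+z_2(v)$, and different $v$ give different classes. Discard $v$ if this class has non-zero weight or contains an item from a position that is not clean. At most $2\epsilon_3n+2D^2\theta n$ clean positions are discarded.

Suppose $v$ is not discarded. By~\eqref{Eqn:Clean} and the independence of the selected roots, its class contains only checks, and at most one check for each word and sign. The $b_w$ are distinct powers of two and the class has weight zero. Hence it contains a positive check $w$, at some clean position $v'$. By~\eqref{Eqn:Clean}, $v'=\phi_{1,w}(u)$ and $v'=\phi_{2,s}(v)$.

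Define an action by $\pi_s=\phi_{2,s}$. We have shown that $\phi_{1,sw'}$ and $\pi_s\phi_{1,w'}$ differ at no more than $(D+1+2D^2)\theta n\le3D^2\theta n$ points. Words in $\set K$ have length at most $k$. By induction, $\phi_{1,w}$ and $\pi_w$ differ at no more than $3kD^2\theta n$ points, and so do their inverses. Thus all but at most
\[
(3k^2D^2+D+1)\theta n\le D^4\theta n<\lambda n
\]
positions $v$ are clean and valid and satisfy $\phi_{1,w}^{-1}(v)=\pi_w^{-1}v$ for all $w\in\set K$.

Take such a $v$. If $\pi_wv=v$, then $\sigma_v(w)=\sigma_v(e)$ by~\eqref{Eqn:Clean}. Conversely, if $\sigma_v(w)=\sigma_v(e)$, then validity and~\eqref{Eqn:Clean} give $z_1(\pi_w^{-1}v)\equiv z_1(v)$ modulo $\set H$. Both roots are selected, so $\pi_wv=v$. Since $\sigma_v$ is a label, $v$ is accepted.
\end{IEEEproof}

\subsection{The Source}

We need a linear code of small bias whose messages are much longer than its coordinate indices. A Reed-Solomon code concatenated with a Hadamard code will do; see~\cite{AGHP}. For $m\ge2$, let $\set Z=\FF_{2^m}\times\FF_{2^m}^{*}$, and write this abelian group additively. Let $\set W$ be the space of functions $\set Z\to\FF_2$ of the form
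\[
f(z_1,z_2)=\mathrm{Tr}\big(z_2\,\varphi(z_1)\big),
\]
where $\varphi$ is a polynomial over $\FF_{2^m}$ of degree less than $m$. The space $\set W$ is invariant under translations of $\set Z$. The average of $(-1)^f$ over $z_2$ is $1$ if $\varphi(z_1)=0$, and $-1/(2^m-1)$ otherwise. Hence $|\set W|=2^{m^2}$, and
\begin{equation}\label{Eqn:Bias}
\big|\EE_{z\in\set Z}(-1)^{f(z)}\big|\le\beta\triangleq m2^{-m}\qquad\text{for all }f\in\set W\setminus\{0\}.
\end{equation}
Take $\epsilon$ from Lemma~\ref{Lem:Rigid} and put $\eta=\epsilon/200$. Since $\log|\set Z|$ and $\log(1/\beta)$ grow linearly in $m$, we can compute an $m$ with
\begin{equation}\label{Eqn:m}
\beta^{\eta/2}\le2^{-D},\qquad |\set Z|^{2P}\,2^{4P}\beta^{-4\eta}\,|\set W|^{-\eta}\le2^{-5D}.
\end{equation}

Each pmf $\nu$ on $\Sigma$ now defines a computation problem. Draw a label $\sigma$ from $\nu$. Then draw, independently and uniformly, $\Theta\in\FF_2^D$, $N\in\Gamma_\sigma^\perp$, and, for each of the $2P$ ports, $F_p,F'_p\in\set W$ and $Z_p,Z'_p\in\set Z$. Put $H_p=F_p(Z_p)+F'_p(Z'_p)$. A subscript $+$ or $-$ denotes the list over all ports of that sign. Define
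\begin{align*}
A&=(\sigma,F_+,Z_-), & T_1&=\Big(Z'_+,\ F'_-,\ \Theta+N+\sum_pH_p\,\xi_{\sigma,p}\Big),\\
B&=(\sigma,Z_+,F_-), & T_2&=(F'_+,\ Z'_-,\ \Theta).
\end{align*}
Sending $(T_1,T_2)$ uncoded takes $r_0=2P\log(|\set W||\set Z|)+2D$ bits.

\subsection{Achievability}

Let $\set N$ be the finite set of pmfs on $\Sigma$ whose values are multiples of $1/\lceil4|\Sigma|/\epsilon\rceil$. If $\Sigma$ is empty, let $\set N$ be empty.

\begin{lemma}\label{Lem:Ach}
If the machine halts, then $R_{CB}\le r_0-2+\epsilon/2$ for some $\nu\in\set N$.
\end{lemma}

\begin{IEEEproof}
Apply Lemma~\ref{Lem:Complete} to a fully accepted action on $[n_0]$. First consider a block of $n_0$ source symbols having exactly the labels given by that lemma. Let $p$ range over all ports of the block, let $\bar p$ be the partner of $p$, and regard $\xi_p$, $\Theta$ and $N$ as vectors in $\FF_2^{Dn_0}$.

For every $p$, the transmitter sends
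\[
Z^0_p=Z'_p-Z_{\bar p}\in\set Z,\qquad F^0_p=F'_p+F_{\bar p}(\,\cdot-Z^0_p)\in\set W .
\]
The ports $p$ and $\bar p$ have opposite signs. So the receiver that wants $Z'_p$ knows $Z_{\bar p}$, the receiver that wants $F'_p$ knows $F_{\bar p}$, and both can decode. Moreover,
\[
H_p=F^0_p(Z'_p)+H^0_p,\qquad\text{where }H^0_p=F_p(Z_p)+F_{\bar p}(Z_{\bar p})=H^0_{\bar p}.
\]
Let $S_+$ and $S_-$ be the sums of $F^0_p(Z'_p)\xi_p$ over the positive and the negative ports. Receiver $1$ knows $S_+$ and receiver $2$ knows $S_-$. The transmitter also sends
\[
\Theta+S_-\qquad\text{and}\qquad\Lambda=N+\sum_pH^0_p\xi_p .
\]
Receiver $2$ recovers $\Theta$. Receiver $1$ adds $S_+$ to the sum of these two vectors and obtains the last part of $T_1$. Matched forms agree on $\set C$ and $N\in\set C^\perp$, so $\Lambda\in\set C^\perp$. It therefore takes only $(D-2)n_0$ bits, and the block is delivered at rate $r_0-2$.

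Let $\nu^*$ be the empirical pmf of the $n_0$ labels. Rounding up gives $\nu\in\set N$ with $\nu\ge(1-\epsilon/4)\nu^*$. Under $\nu$, with probability tending to one, a fraction $1-\epsilon/4-o(1)$ of $n$ source symbols can be arranged into such blocks. All terminals know the labels, so they agree on the arrangement. Send the remaining symbols uncoded.
\end{IEEEproof}

\subsection{Converse}

\begin{lemma}\label{Lem:Conv}
If the machine does not halt, then $E\ge r_0-2+\epsilon$ for every $\nu$.
\end{lemma}

\begin{IEEEproof}
Fix guessing functions and condition on the labels $\sigma_1,\ldots,\sigma_n$. Then $\mbf A$ and $\mbf B$ are independent and uniform. Let $p$ range over all $2Pn$ ports. Denote the guesses by $\hat F'_p$ and $\hat Z'_p$, and the last parts of the two guesses by $\hat\Theta_1$ and $\hat\Theta_2$. Put $\Gamma=\prod_v\Gamma_{\sigma_v}$.

The vector $N$ equals a given $y\in\FF_2^{Dn}$ with probability $2^{-Dn}\sum_{c\in\Gamma}(-1)^{\langle c,y\rangle}$. Hence
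\begin{equation}\label{Eqn:Fourier}
\Pr[\text{both guesses are correct}]=2^{-nr_0}\sum_{c\in\Gamma}\EE\chi_c,
\end{equation}
where $\chi_c$ is the following function of $(\mbf A,\mbf B)$:
\[
\chi_c=(-1)^{\langle c,\hat\Theta_1+\hat\Theta_2\rangle}\prod_{p\in I_+(c)\cup I_-(c)}(-1)^{F_p(Z_p)+\hat F'_p(\hat Z'_p)} .
\]

\emph{Step 1: light inputs contribute little.}
Fix $c$ and abbreviate $I_\pm=I_\pm(c)$. Let
\[
U_c=(\hat Z'_{I_+},Z_{I_-},\hat F'_{I_-}),\qquad \tau=2^{-Pn}(\beta/|\set W|)^{\eta n}.
\]
Note that $U_c$ is a function of $\mbf A$. Call a value of $\mbf A$ \emph{$c$-heavy} if its value of $F_{I_+}$ has conditional probability greater than $\tau$ given its value of $U_c$. Otherwise call it \emph{$c$-light}. Make the same definition for $\mbf B$ with the signs exchanged.

We can write $\chi_c=\alpha(\mbf A)\,\alpha'(U_c,\mbf B)\prod_{p\in I_+}(-1)^{F_p(Z_p)}$, where $\alpha$ and $\alpha'$ take the values $\pm1$. We now argue as in the leftover hash lemma~\cite{ILL}. Let $\tilde{\mbf A}$ be a conditionally independent copy of $\mbf A$ given $U_c$. Let $d$ be the number of $p\in I_+$ with $F_p\ne\tilde F_p$. For any function $\psi$ with values in $[0,1]$, the Cauchy-Schwarz inequality over $\mbf B$ and~\eqref{Eqn:Bias} give
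\[
\big|\EE[\chi_c\,\mbf 1\{\mbf A\text{ light}\}\,\psi(\mbf B)\mid U_c]\big|^2\le\EE[\mbf 1\{\tilde{\mbf A}\text{ light}\}\,\beta^{d}\mid U_c]\le\beta^{\eta n}+\tau\,2^{Pn}|\set W|^{\eta n}=2\beta^{\eta n}.
\]
Here $2^{Pn}|\set W|^{\eta n}$ bounds the size of a Hamming ball of radius $\eta n$ in $\set W^{I_+}$. The same estimate holds with the receivers exchanged.

Let $\set F(\mbf A,\mbf B)$ be the set of $c\in\Gamma$ for which both $\mbf A$ and $\mbf B$ are $c$-heavy. Split $\EE\chi_c$ according to whether $\mbf A$ is light, $\mbf A$ is heavy and $\mbf B$ is light, or both are heavy. By~\eqref{Eqn:m},
\begin{equation}\label{Eqn:Heavy}
\sum_{c\in\Gamma}\EE\chi_c\le\EE|\set F(\mbf A,\mbf B)|+2^{Dn}\cdot2\sqrt2\,\beta^{\eta n/2}\le\EE|\set F(\mbf A,\mbf B)|+3 .
\end{equation}

\emph{Step 2: heavy terms are jointly balanced.}
Fix $c^1,\ldots,c^4\in\Gamma$, not necessarily distinct, and put $J_\pm=\bigcup_iI_\pm(c^i)$. The triple $(\hat Z'_{J_+},Z_{J_-},\hat F'_{J_-})$ takes at most $|\set Z|^{2Pn}|\set W|^{|J_-|}$ values, and it determines every $U_{c^i}$. Given $U_{c^i}$, at most $1/\tau$ values of $F_{I_+(c^i)}$ are heavy. Since $F_{J_+}$ is uniform on $\set W^{J_+}$,
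\[
\Pr[\mbf A\text{ is }c^i\text{-heavy for all }i]\le\tau^{-4}|\set Z|^{2Pn}|\set W|^{|J_-|-|J_+|}.
\]
By~\eqref{Eqn:m}, this is at most $2^{-5Dn}$ if $|J_+|-|J_-|>5\eta n$. The same bound holds for $\mbf B$ if $|J_-|-|J_+|>5\eta n$. There are at most $2^{4Dn}$ quadruples. Hence, outside an event of probability at most $2\cdot2^{-Dn}$, every quadruple from $\set F(\mbf A,\mbf B)$ satisfies
\begin{equation}\label{Eqn:Union}
\big||J_+|-|J_-|\big|\le5\eta n .
\end{equation}

For bits $x_1,\ldots,x_j$, expanding $\prod_i(2(1-x_i)-1)$ gives the identity of integers
\[
x_1\oplus\cdots\oplus x_j=\sum_{\emptyset\ne J\subseteq[j]}(-1)^{j-|J|}\,2^{|J|-1}\max_{i\in J}x_i .
\]
For $j\le4$, the absolute values of the coefficients sum to at most $40$. Apply this identity at every port. By~\eqref{Eqn:Union}, every sum of at most four members of $\set F(\mbf A,\mbf B)$ has imbalance at most $200\eta n=\epsilon n$ in absolute value.

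\emph{Step 3: counting.}
Outside the exceptional event, Lemma~\ref{Lem:Rigid} and Lemma~\ref{Lem:BCLV}(ii) give $|\set F(\mbf A,\mbf B)|<2^{(2-\epsilon)n}$. Thus $\EE|\set F(\mbf A,\mbf B)|\le2^{(2-\epsilon)n}+2$. This holds for every label sequence, so~\eqref{Eqn:Fourier} and~\eqref{Eqn:Heavy} give $\omega_n\le6\cdot2^{-n(r_0-2+\epsilon)}$.
\end{IEEEproof}

\subsection{Proofs of Proposition~\ref{Prop:Gap} and Theorem~\ref{Thm:CB}}

Choose an integer $j\ge2(C+1)/\epsilon$. For each $\nu\in\set N$, put on the list the problem whose letters are $j$ independent copies of $(A,B,T_1,T_2)$. Its rate is at most $jR_{CB}$ and its guessing exponent is $jE$. Compute a rational $r$ with $0\le r-j(r_0-2+\epsilon/2)\le1$. Lemmas~\ref{Lem:Ach} and~\ref{Lem:Conv} now give Proposition~\ref{Prop:Gap}.

Suppose an algorithm approximates $R_{CB}$, or $E$, to within an integer $C_0$. Run it on the list for $C=2C_0+1$. By Lemma~\ref{Lem:Guess}, the machine halts if and only if some output is at most $r+C_0$. This would decide the halting problem, which proves Theorem~\ref{Thm:CB}. \hfill\IEEEQED

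\section{Source Coding: Auxiliary Results \& Proofs}\label{Sec:5}

\subsection{Making the Side Information Complementary}

In the relay downlink, the two receivers together know the whole source. The next lemma shows that this is no real restriction. We split $T$ into two shares that are almost useless unless they are brought together.

\begin{lemma}\label{Lem:Embed}
Given a rational computation problem and a rational $\eta>0$, one can compute a rational instance with $\{0,1\}$-valued difference distortion measures such that
\[
E-\eta\le R(0,0)\le R_{CB},\qquad R_L(0,0)\le\max\{H(T_1|A),H(T_2|B)\}.
\]
\end{lemma}

\begin{IEEEproof}
\emph{Construction.}
Regard $A$ and $B$ as elements of $\ZZ_{l_0}$ for some $l_0$. Choose rationals $\vartheta,\beta_0\in(0,1)$ with $|\set T|^\vartheta+2\beta_0^\vartheta|\set T|<2^\eta$. We need a prime $l>l_0$, non-empty sets $\set E_t\subseteq\ZZ_l$ for $t=(t_1,t_2)\in\set T$, and offsets $o_1(t_1),o_2(t_2)\in\ZZ_l$. With $\set L_i=\bigcup_t(\set E_t+o_i(t_i))$, they must satisfy the following.
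\begin{enumerate}
\item[(a)] The sets $\set E_t$ are disjoint.
\item[(b)] For each $i$ and each $g\in\ZZ_l$, all $t$ for which $\set E_t+g$ meets $\set L_i$ have the same component $t_i$.
\item[(c)] Every non-trivial character of $\ZZ_l$ has average of modulus less than $\beta_0$ on every $\set E_t$.
\end{enumerate}

Choose the offsets, and $\lfloor l^{1/5}\rfloor$ elements for each $\set E_t$, independently and uniformly. Write $t_i(\zeta)=t_i$ if $\zeta$ was drawn for $\set E_t$. A failure of (b) gives drawn elements with
\[
\zeta_1-\zeta_2=\zeta_3-\zeta_4+o_i(t_i(\zeta_3))-o_i(t_i(\zeta_4)),\qquad t_i(\zeta_1)\ne t_i(\zeta_2).
\]
If $t_i(\zeta_3)\ne t_i(\zeta_4)$, then an offset has coefficient $\pm1$ in this equation. Otherwise one of $\zeta_1,\zeta_2$ does. So each of these $O(l^{4/5})$ equations has probability $1/l$, as does each coincidence between two draws. Property (c) follows from Hoeffding's inequality and a union bound. All three properties thus hold with probability tending to one as $l\to\infty$, and an exhaustive search finds suitable data.

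Let $G$ be uniform on $\ZZ_l$ and independent of $(A,B,T)$. Given these variables, let $\zeta$ be uniform on $\set E_T$. Put
\[
G'=G+\zeta,\qquad Y=(A,G),\qquad X=(B,G').
\]
All four alphabets of the instance are the cyclic group $\ZZ_{l_0}\times\ZZ_l$. Let $\delta_1=0$ if the second component of $x-\hat x$ lies in $\set L_1$. Let $\delta_2=0$ if the second component of $\hat y-y$ lies in $\set L_2$. Both measures equal $1$ otherwise.

\emph{Upper bounds.}
By (a), $(X,Y)$ determines $(A,B,T)$. If the receivers learn $T_1$ and $T_2$, then $\hat X=(0,G-o_1(T_1))$ and $\hat Y=(0,G'+o_2(T_2))$ have zero distortion. This proves both upper bounds.

\emph{Lower bound.}
Suppose receiver $1$ outputs a letter with second component $\hat g$. It knows $g=G-\hat g$, and its distortion is zero only if $\zeta+g\in\set L_1$. By (b), $g$ then determines $T_1$. The same applies to receiver $2$. So a code with vanishing distortions solves the computation problem $(Y,X,T_1,T_2)$. By Lemma~\ref{Lem:Guess}, it suffices to show that this problem has guessing exponent at least $E-\eta$.

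Fix guessing functions of $\mbf Y$ and of $\mbf X$. For $J\subseteq[n]$, let $\Pi(J)$ be their probability of joint success when each $G'_v$ with $v\notin J$ is replaced by a fresh uniform variable. Put $\Pi_I=\sum_{J\subseteq I}(-1)^{|I\setminus J|}\Pi(J)$, so that $\Pi([n])=\sum_I\Pi_I$. We bound $\Pi_I$ in two ways.

First, let $J\subseteq I$. Condition on $\mbf G$, $\mbf G'$ and the symbols $(A_v,B_v,T_v)$ with $v\in I$. The other symbols are still iid, so $\Pi(J)\le2^{-E(n-|I|)}$. Hence $|\Pi_I|\le2^{|I|}2^{-E(n-|I|)}$.

Second, let $\mathsf K_t$ and $\mathsf J$ be the operators on $L^2(\ZZ_l)$, with the uniform probability measure, that average over shifts by $\set E_t$ and by $\ZZ_l$. Characters diagonalise both, so $\|\mathsf K_t-\mathsf J\|\le\beta_0$ by (c). Given $(\mbf A,\mbf B,\mbf T)$, the two success events have indicators $u(\mbf G)$ and $u'(\mbf G')$. The quantity $\Pi_I$ is the expectation of
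\[
\Big\langle u,\ \Big(\bigotimes_{v\in I}(\mathsf K_{T_v}-\mathsf J)\otimes\bigotimes_{v\notin I}\mathsf J\Big)u'\Big\rangle .
\]
Hence $|\Pi_I|\le\beta_0^{|I|}$.

Take the geometric mean of the two bounds with weights $1-\vartheta$ and $\vartheta$, and sum over $I$. Since $2^E\le|\set T|$,
\[
\Pi([n])\le\big(2^{-(1-\vartheta)E}+2\beta_0^\vartheta\big)^n\le2^{-nE}\big(|\set T|^\vartheta+2\beta_0^\vartheta|\set T|\big)^n\le2^{-n(E-\eta)} .
\]
\end{IEEEproof}

\subsection{Proofs of Theorems~\ref{Thm:Main} and~\ref{Thm:Two}}

Suppose that $|\Phi-R(0,0)|$ is at most an integer $C_0$ on the instances in Theorem~\ref{Thm:Main}. Given a Turing machine, apply Proposition~\ref{Prop:Gap} with $C=2C_0+2$. Convert each problem on the list by Lemma~\ref{Lem:Embed} with $\eta=1$, and run $\Phi$. If the machine halts, some output is at most $r+C_0$. Otherwise every output is at least $r+C_0+1$. This would decide the halting problem, which proves Theorem~\ref{Thm:Main}.

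For Theorem~\ref{Thm:Two}, let $A$ and $B$ be constant, and let $T_1$ and $T_2$ be independent fair bits. Then $E=2$ and $H(T_1)=H(T_2)=1$. Apply Lemma~\ref{Lem:Embed}. \hfill\IEEEQED

\subsection{Proof of Theorem~\ref{Thm:Binary}}

In the stated range, $R_{X|Y}(d_1)=H(X|Y)-h(d_1)$ and $R_{Y|X}(d_2)=H(Y|X)-h(d_2)$~\cite{Gray}. Both therefore equal $R_L(d_1,d_2)$. Suppose that $R(d_1,d_2)=R_L(d_1,d_2)$, and take codes that approach this rate and these distortions as $n\to\infty$. Apply each code after a uniformly random permutation of the positions. Let $M$ consist of the message and the permutation, so that all entropies below are symmetric in the positions.

There is a positive sequence $\varepsilon_n\to0$ such that $\Pr[X_j\ne\hat X_j]\le d_1+\varepsilon_n$ for all $j$, and the numbers $a_j=H(X_j|X^{j-1},\mbf Y,M)$ satisfy
\[
a_j\le h(d_1)+\varepsilon_n,\qquad\sum_ja_j=H(\mbf X|\mbf Y,M)\ge n(h(d_1)-\varepsilon_n).
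\]
The first inequality is Fano's, and the second follows from the rate. Choose $\varepsilon_n$ to serve for receiver $2$ as well, and put $i=n-\lceil n\sqrt{\varepsilon_n}\rceil$. By symmetry $a_j$ is non-increasing, so $a_i\ge h(d_1)-2\sqrt{\varepsilon_n}$. Put $C=(M,X^{i-1},Y^{i-1})$. Symmetry also gives
\[
H(X_i|Y_i,C)\le\tfrac1iH(X^i|Y^i,M)\le\tfrac1i\big(H(\mbf X|\mbf Y,M)+n-i\big)\le h(d_1)+o(1).
\]
Consequently $I(X_i;Y_{i+1}^n|Y_i,C)\to0$.

Let $\alpha=\Pr[X_i\ne\hat X_i|X^{i-1},\mbf Y,M]$. Then $\EE\alpha\le d_1+o(1)$ and $\EE h(\alpha)=a_i\ge h(d_1)-o(1)$. Since $h$ is strictly concave and $d_1\le1/2$, we have $\alpha\to d_1$ in probability. By Pinsker's inequality, the distance from $\Pr[X_i=1|Y_i,C]$ to $\{d_1,1-d_1\}$ tends to zero in probability. Likewise $\Pr[Y_i=1|X_i,C]$ approaches $\{d_2,1-d_2\}$.

The conditional pmf of $(X_i,Y_i)$ given $C$ is a random point of a compact simplex, and its mean is $q_{XY}$. Passing to a weak subsequential limit shows that $q_{XY}$ is a mixture of pmfs $p$ with
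\[
p(x|y)\in\{d_1,1-d_1\},\qquad p(y|x)\in\{d_2,1-d_2\}
\]
wherever these are defined. Such a $p$ has full support. Its cross ratio $p(0,0)p(1,1)/(p(0,1)p(1,0))$ lies in $\{1,((1-d_j)/d_j)^{\pm2}\}$ for both $j=1$ and $j=2$. As $d_1\ne d_2$, the ratio is $1$. So $p$ is a product pmf, and it gives the event $X\ne Y$ probability at least $d_1\star d_2$. The same then holds for $q_{XY}$, contrary to the hypothesis. \hfill\IEEEQED

\section{Conclusion}\label{Sec:6}

With common reconstructions, the RD function of the relay downlink has a single-letter formula~\cite{TGK}. Without them it cannot be computed, even up to an additive constant (Theorem~\ref{Thm:Main}), and neither can the two-receiver Heegard-Berger function (Theorem~\ref{Thm:CB}). The cut-set bound can lose a factor arbitrarily close to two (Theorem~\ref{Thm:Two}), and it is already loose for binary sources (Theorem~\ref{Thm:Binary}).

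The alphabets in our reduction grow with the Turing machine, and the distortion measures are not Hamming measures. We have not determined whether $R(d_1,d_2)$ is computable for each fixed alphabet size, or for Hamming distortions. We also do not know whether some computable bound is always within a constant factor smaller than two.

\end{document}
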